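\documentclass[reqno]{amsart}
\usepackage{enumerate,amsmath,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\def\ep{\varepsilon}
\def\la{\lambda}
\def\Om{\Omega}
\def\Si{\Sigma}
\def\mR{\mathbb{R}}
\def\mZ{\mathbb{Z}}
\def\cE{\mathcal{E}}
\def\dist{\mathrm{d}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\ch}{ch}

\begin{document}

\title[Optimal area bounds for the positive mass theorem]{About the optimal area bound in the stability of the positive mass theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(M,g)$ be an asymptotically flat manifold of dimension $n\geq3$ with non-negative scalar curvature and mass $m>0$, for instance the blow-up of a closed manifold by the Green function of its Yamabe operator. We show that $M$ becomes almost Euclidean at all scales much larger than $m^{1/(n-2)}$ after removing a set whose boundary has area at most $C_nm^{(n-1)/(n-2)}$. The constant $C_n$ does not depend on the required precision. For orientable manifolds of dimension $3$ we obtain the sharp bound $16\pi m^2$, which proves a conjecture of Ilmanen.
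\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Consider a closed Riemannian manifold $(M,g)$ of dimension $n\geq 3$ whose Yamabe operator is positive and whose metric is flat near a point $p$. The constant term $m(M,g)$ of the Green function at $p$ is a positive multiple of the ADM mass of an asymptotically flat metric on $M\setminus\{p\}$. Hermann and Humbert \cite{HH} found a variational formula for this number. They deduced that, for $n\geq5$, the inequality $m(M,g)\geq0$ holds on all closed $n$-manifolds once it holds on one simply connected non-spin $n$-manifold.

The positive mass theorem, due to Schoen and Yau \cite{SY79} in low dimensions and to Witten \cite{W} for spin manifolds, is now available in every dimension: see Brendle and Wang \cite{BW}, and also \cite{SY22,BHHSZ}. We take it as our starting point. Our aim is to replace the lower bound $0$ by an optimal measure of the deviation from Euclidean space.

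From now on, $(M,g)$ is a complete asymptotically flat manifold with a distinguished end of mass $m$. An \emph{exterior domain} is a closed connected set $\Om$ with smooth compact boundary which is the union of a compact set and a neighborhood of infinity in this end. We write $|\partial\Om|$ for the area of its boundary and $\dist_\Om$ for its length metric.

\begin{definition}
An exterior domain $\Om$ is \emph{$(\ep,\ell)$-Euclidean} if there is a Borel map $\Phi:\Om\to\mR^n$ with $\ell$-dense image such that for all $x,y\in\Om$
\[
\big|\dist_\Om(x,y)-|\Phi(x)-\Phi(y)|\big|\leq\ep|\Phi(x)-\Phi(y)|+\ell .
\]
We add the words \emph{with volume control} if moreover $|\vol(\Phi^{-1}(U))-\vol(U)|\leq\ep\vol(U)+\ell^n$ for all bounded Borel sets $U\subset\mR^n$.
\end{definition}

A manifold of small mass may contain deep wells, and also thin regions which shorten distances \cite{KX}. Huisken and Ilmanen \cite{HI} conjectured that one nevertheless gets convergence to $\mR^3$ as $m\to0$ after removing sets whose boundary area tends to $0$. Ilmanen conjectured that the area $16\pi m^2$ is enough (see \cite[Conjecture 1.2]{DS}). Dong and Song \cite{DS} proved the first conjecture, with the area bound $m^2/\xi(m)$ for any given positive continuous function $\xi$ tending to $0$ at $0$. Wang and Zhang \cite{WZ} extended the convergence to all dimensions. For a distortion of order $\ep$ they remove a set of boundary area $C(m/\ep^2)^{(n-1)/(n-2)}$. In both results the ratio of the area bound to $m^{(n-1)/(n-2)}$ blows up as the precision improves. Our first result removes this loss.

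\begin{theorem}\label{main1}
For every $n\geq3$ there is a constant $C_n$, and for every $\ep\in(0,1)$ a constant $L=L(n,\ep)$, with the following property. If $\scal_g\geq0$ and $m>0$, then $M$ contains an exterior domain $\Om$ which is $(\ep,Lm^{1/(n-2)})$-Euclidean with volume control and satisfies
\[
|\partial\Om|\leq C_n\,m^{\frac{n-1}{n-2}} .
\]
\end{theorem}

Our main result gives the best constant in dimension $3$.

\begin{theorem}\label{main2}
For every $\ep\in(0,1)$ there is a constant $L=L(\ep)$ with the following property. If $M$ is orientable of dimension $3$, $\scal_g\geq0$ and $m>0$, then $M$ contains an $(\ep,Lm)$-Euclidean exterior domain $\Om$ such that
\[
|\partial\Om|\leq16\pi m^2 .
\]
\end{theorem}

In the Schwarzschild manifold with two ends, every exterior domain has boundary area at least $\omega_{n-1}(2m)^{(n-1)/(n-2)}$, where $\omega_{n-1}=\vol(S^{n-1})$. Hence the order in Theorem \ref{main1} and the constant in Theorem \ref{main2} are optimal. Given masses $m_i\to0$, we may let $\ep_i\to0$ so slowly that $L(n,\ep_i)m_i^{1/(n-2)}\to0$. This gives the following corollary, whose second part is Ilmanen's conjecture.

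\begin{corollary}
Let $(M_i,g_i)$ be asymptotically flat $n$-manifolds with $\scal_{g_i}\geq0$ and $0<m_i\to0$.
\begin{enumerate}[1.]
\item There are exterior domains $\Om_i$ with $|\partial\Om_i|\leq C_nm_i^{(n-1)/(n-2)}$ such that $(\Om_i,\dist_{\Om_i})\to\mR^n$ in the pointed measured Gromov--Hausdorff sense, for any base points.
\item If $n=3$ and the $M_i$ are orientable, there are exterior domains $\Om_i$ with $|\partial\Om_i|\leq16\pi m_i^2$ such that $(\Om_i,\dist_{\Om_i})\to\mR^3$ in the pointed Gromov--Hausdorff sense, for any base points.
\end{enumerate}
\end{corollary}

We do not determine the best constant for $n\geq4$, and Theorem \ref{main2} does not assert volume control.

The difficulty in Theorem \ref{main2} is that a horizon may use up almost all of the allowed area, while wells and shortcuts still have to be cut off. We treat shortcuts by showing that, if the Penrose inequality holds with deficit $\delta$, they can be blocked by a surface of area $O(\delta^2)$. We treat wells by adding their cost to the area functional and proving the Penrose inequality for the new functional. An error term appears at first, and an iteration along a conformal flow removes it.

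Several tools come from earlier work. The charts of Section \ref{charts} are those of Wang and Zhang \cite{WZ}, and the selection of level sets is due to Dong and Song \cite{DS}. Our flow is a variant of Bray's \cite{B}, with more general conformal factors in the spirit of Jauregui \cite{J}. Dong \cite{D} combined Bray's flow and doubling argument with \cite{DS} to obtain a qualitative stability theorem for the Penrose inequality. The penalized area functionals are Gromov's $\mu$-bubble functionals \cite{G}, which Zhu \cite{Z} applied to the Penrose inequality without horizon.

\medskip\noindent The plan is the following:
\begin{itemize}
\item Section \ref{prelim} fixes the notation and lists the results we quote;
\item Section \ref{charts} constructs almost Euclidean charts, and Section \ref{proof1} proves Theorem \ref{main1};
\item Sections \ref{conformal} and \ref{almost} develop the three-dimensional tools, and Section \ref{proof2} proves Theorem \ref{main2};
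\item Section \ref{yamabe} returns to the mass of the Yamabe operator.
\end{itemize}

\section{Preliminaries}\label{prelim}

\subsection{Notation}

An asymptotically flat manifold is connected and has finitely many ends. On each end the metric differs from the Euclidean one by a tensor in $C^{2,\alpha}_{-\tau}$ with $\tau>\frac{n-2}2$, and the scalar curvature is integrable. ``Infinity'' refers to the distinguished end unless stated otherwise. The mean curvature $H$ of $\Si=\partial\Om$ is computed with the normal $\nu$ pointing into $\Om$, so that large coordinate spheres have $H>0$.

For a set $F\subset\Om$ of finite perimeter, $P_\Om(F)$ is its perimeter in the interior of $\Om$, and $|F\cap\Si|$ is the area of its trace on $\Si$. We call $\Om$ \emph{outer-minimizing} if $|F\cap\Si|\leq P_\Om(F)$ for all bounded $F$. We use the standard compactness and regularity theory of almost minimizing boundaries, see \cite{M} and \cite[Section 1]{HI}. The letters $C,c$ denote positive constants which may change from line to line.

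\subsection{Known results}\label{known}

Assume that $\scal_g\geq0$.

\begin{enumerate}[(a)]
\item \emph{Positive mass theorem} \cite{BW}, in the form of \cite[Theorem 2.1]{WZ}. We have $m\geq0$. By the usual rigidity argument \cite{L}, equality holds only for $\mR^n$.
\item \emph{Density} \cite{SY81,L}. For every $\tau>0$ there is a metric $g'$ with $\scal_{g'}\geq0$, $e^{-\tau}g\leq g'\leq e^\tau g$ and $|m'-m|\leq\tau$, whose ends are harmonically flat, i.e.\ scalar-flat and conformal to the Euclidean metric.
\item \emph{Minimal graphs} \cite[Theorem 3.1 and Lemma 3.3]{WZ}. Let $M$ have one end, which is harmonically flat. For a small $a=a(n)>0$ there are smooth functions $F_1,\dots,F_n$ on $M$ with minimal graphs in $M\times\mR$ such that $F_j=ax^j+v_j+O_{3,\alpha}(r^{9/4-n})$, where $|\partial^kv_j|\leq C_{n,k}\,m\,r^{3-n-k}$.
\end{enumerate}
Now let $M$ be orientable of dimension $3$.
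\begin{enumerate}[(a)]
\setcounter{enumi}{3}
\item \emph{Exterior region} \cite[Lemma 4.1]{HI}. The end lies in an exterior region $X$, the metric completion of an open subset of $M$. It has one end and is outer-minimizing. Its boundary is compact, minimal and possibly empty, and $X$ contains no other compact minimal surface.
\item \emph{Harmonic coordinates} \cite{BKKS}, see also \cite[Sections 2 and 3]{DS}. The harmonic functions $u^1,u^2,u^3$ on $X$ with Neumann boundary condition which are asymptotic to the coordinates form a diffeomorphism near infinity, and $\int_X|\nabla^2u^j|^2/|du^j|\,dv\leq16\pi m$.
\item \emph{Penrose inequality} \cite{B}. Let $\Om$ be an asymptotically flat $3$-manifold with one end, $\scal\geq0$, and compact boundary with $H\leq0$. Then the infimum of $|\partial\Om'|$ over exterior domains $\Om'\subset\Om$ is at most $16\pi m^2$. If $|\partial X|=16\pi m^2$, then $X$ is the exterior of the horizon in a Schwarzschild manifold.
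\end{enumerate}

\subsection{An iteration lemma}

We need De Giorgi's iteration with an additive error.

\begin{lemma}\label{iteration}
Let $y\geq0$ be non-increasing on $[k_0,k_1]$, let $\delta\geq0$, and assume that $y(k')\leq\delta+C(k'-k)^{-6}y(k)^2$ whenever $k<k'$. If $y(k_0)$ is small enough in terms of $C$ and $k_1-k_0$, then $y(k_1)\leq2\delta$.
\end{lemma}

\begin{proof}
Otherwise the numbers $y_j:=y(k_1-2^{-j}(k_1-k_0))$ satisfy $y_{j+1}\leq C'64^jy_j^2$. If $y_0\leq(64C')^{-1}$, induction gives $y_j\leq64^{-j}y_0$. Thus $y(k_1)=0$, a contradiction.
\end{proof}

\section{Almost Euclidean charts}\label{charts}

In this section $N$ is either $M$ or an exterior domain.

\begin{definition}
An \emph{$\ep$-chart} on $N$ is a pair of smooth maps $u:N\to\mR^n$ and $w:N\to[0,1]$ such that $u$ restricts to a diffeomorphism between neighborhoods of infinity, $w=0$ near infinity, $w=1$ far out in the other ends, and
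\[
e^{-\ep}|V|\leq|du(V)|\leq e^\ep|V|\quad\text{for all vectors $V$ at points of }\{w<1\}.
\]
Its \emph{energy} is $\int_N|dw|^2\,dv$.
\end{definition}

It is enough to find a locally Lipschitz $w$ which tends to $0$ at infinity, since we can then smooth $\min\{1,(3w-1)_+\}$. In particular, if $f$ tends to $0$ at infinity, we may start from $\min\{1,w+|f|/\ep\}$ and arrange that $|f|<\ep$ on $\{w<1\}$. The new energy is at most $C\int_{\{w<1,\,|f|<\ep\}}(|dw|^2+\ep^{-2}|df|^2)\,dv$. We call this \emph{adding $f$ to the chart}.

\subsection{Existence}

In dimension $3$ we put $D(f):=\frac1{4\pi}\int_\Om|df|^2dv$. For a compact set $K\subset\Om$, we let $\capa(K)$ be the infimum of $D(f)$ over locally Lipschitz functions on $\Om$ with $f\geq1$ on $K$ and $f\to0$ at infinity. The minimizer for $K=\partial\Om$ is called the \emph{potential} of $\partial\Om$.

\begin{proposition}\label{existence}
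Let $\ep\in(0,1]$ and $\scal_g\geq0$.
\begin{enumerate}[1.]
\item If $m>0$, there are $u,w,w_1$ on $M$ such that $(u,w)$ is an $\ep$-chart of energy at most $C(n)m/\ep^2$ and $(u,w_1)$ is a $1$-chart of energy at most $C(n)m$.
\item Let $(\Om,g)$ be as in (f) and let $\varphi$ be the potential of $\partial\Om$. Then $\capa(\partial\Om)\leq m$. For every $\delta>m-\capa(\partial\Om)$, the metric $(1-\varphi/2)^4g$ on $\Om$ has an $\ep$-chart of energy at most $C\delta/\ep^2$.
\end{enumerate}
\end{proposition}

\begin{proof}
Assume first that $M$ has a single, harmonically flat end. We follow \cite{WZ}. Let $F_j$ be as in (c), and put $\gamma_j:=g+dF_j^2$, $\Theta_j:=(1+|dF_j|^2)^{-1/2}$ and $g_j:=\Theta_j^{2/(n-1)}\gamma_j$. Let $A_j$ be the second fundamental form of the graph. The Gauss equation and the Jacobi equation for $\Theta_j$ give
\[
\Theta_j^{\frac2{n-1}}\scal_{g_j}=\scal_g+|A_j|^2+\tfrac n{n-1}|d\log\Theta_j|^2_{\gamma_j}.
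\]
By (c), after a linear change of coordinates $g_j$ is asymptotically flat with mass $m_j\leq C(n)m$. Let $\phi_j\in(0,1]$ tend to $1$ at infinity and make $\phi_j^{4/(n-2)}g_j$ scalar-flat. The mass of this metric is non-negative, which means that
\[
\int_M\Big(\tfrac{4(n-1)}{n-2}|d\phi_j|_{g_j}^2+\scal_{g_j}\phi_j^2\Big)dv^{g_j}\leq2(n-1)\omega_{n-1}m_j .
\]
Put $u:=(F_1,\dots,F_n)/a$ and, with a large dimensional constant $C$,
\begin{equation}\label{defect}
w:=\min\Big\{1,\frac C\ep\Big(\sum_{j,k}|g(du^j,du^k)-\delta_{jk}|+\sum_j(1-\phi_j)\Big)\Big\}.
\end{equation}
On $\{w<1\}$ the metrics $g_j$ and $g$ are comparable, $\phi_j\geq\frac12$, and $\scal_{g_j}\geq c|\nabla^2u^j|^2$. Hence $w$ has energy at most $C(n)m/\ep^2$. The map $u$ does not depend on $\ep$.

For general $M$ we apply (b) with $\tau$ small. Let $\phi$ be the $g'$-harmonic function tending to $1$ at infinity and to $0$ in the other ends. The metric $\phi^{4/(n-2)}g'$ extends smoothly when each other end is closed by a point. Its mass is $m'-c(n)\int|d\phi|^2dv$, and this is non-negative. We take the charts just constructed for this metric and add $C(1-\phi)$ to them. This proves Point 1.

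For Point 2 we use the construction in the proof of \cite[Theorem 9]{B}. Since $H\leq0$, the doubled metric on the double of $\Om$ is a uniform limit of smooth metrics with $\scal\geq0$, harmonically flat ends and converging masses; see also \cite{Mi}. On the first copy of $\Om$ the corresponding functions $\phi$ converge uniformly to $1-\varphi/2$. The masses of the metrics with the second end closed converge to $m-\capa(\partial\Om)$. It remains to restrict their charts to the first copy.
\end{proof}

\subsection{Properties of charts}

\begin{lemma}\label{basic}
Let $(u,w)$ be a $3$-chart of energy $E_w$ on $N$. Assume that $|F\cap\partial N|\leq2P_N(F)$ for all bounded $F$. Let $f$ be Lipschitz with compact support in $\{w<1\}$. The following holds with dimensional constants.
\begin{enumerate}[1.]
\item If $F$ is relatively compact in $\{w<1\}$, then $\vol(F)^{\frac{n-1}n}\leq CP_N(F)$. Moreover $\|f\|_{2n/(n-2)}\leq C\|df\|_2$, and $\|f\|_{L^4(\partial N)}\leq C\|df\|_2$ if $n=3$.
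\item Summing over the unit lattice cubes $Q\subset\mR^n$, we have
\[
\sum_Q\|f\|^2_{L^{2n/(n-2)}(u^{-1}Q)}\leq C\int_N(|df|^2+f^2)\,dv .
\]
If $n=3$, the same bound holds for $\sum_Q\|f\|^2_{L^4(\partial N\cap u^{-1}Q)}$.
\item For every interval $I\Subset(0,1)$ we have $\vol\{w\in I\}\leq C_IE_w^{\frac n{n-2}}$, and $I$ contains a regular value $t$ with $|\{w=t\}|\leq C_IE_w^{\frac{n-1}{n-2}}$.
\item If $n=3$ and $N$ is an exterior domain, there is a bounded set $F_*$ with $P_N(F_*)\leq CE_w^2$ such that $\vol(F\setminus F_*)\leq K_0P_N(F)^{3/2}$ for all bounded $F$. Here $K_0\geq1$ is a universal constant.
\end{enumerate}
\end{lemma}

\begin{proof}
The multiplicity of $u|_F$ is an integer-valued function on $\mR^n$ of total variation at most $CP_N(F)$. The Euclidean Sobolev inequality gives the first claim. By the coarea formula, $\|f\|_{n/(n-1)}+\|f\|_{L^1(\partial N)}\leq C\|df\|_1$, and applying this to powers of $|f|$ completes Point 1. For Point 2 we apply Point 1 to $f\cdot(\chi_Q\circ u)$, where $\chi_Q$ is a cut-off function for $Q$. The volume bound in Point 3 is Point 1 for a cut-off function of $w$. The area bound then follows from the coarea formula and the Cauchy--Schwarz inequality.

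For Point 4, take $t$ from Point 3 and let $F_*$ minimize $P_N$ among bounded sets containing $\{w>t\}$. Large coordinate spheres are barriers for this problem. Submodularity of the perimeter gives $P_N(F\cap F_*)\leq P_N(F)$. Hence $P_N(F\setminus F_*)\leq2P_N(F)$, and Point 1 applies to $F\setminus F_*$.
\end{proof}

\begin{lemma}\label{skeleton}
Let $(u,w)$ be an $\ep$-chart with $\ep\leq3$. Let $E\subset\{w<1\}$ be a closed neighborhood of infinity whose boundary, including the part in $\partial N$, has area at most $A$. Then the following holds with $C=C(n,\ep,A)$.
\begin{enumerate}[1.]
\item $\int_{\mR^n}|\#(E\cap u^{-1}(z))-1|\,dz\leq C$.
\item There is a neighborhood of infinity $\Lambda\subset E$ such that $\vol(E\setminus\Lambda)\leq C$, the set $u(\Lambda)$ is $C$-dense, and any $x,y\in\Lambda$ are joined in the interior of $E$ by a curve of length at most $e^{3\ep}|u(x)-u(y)|$.
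\end{enumerate}
\end{lemma}

\begin{proof}
The integrand in Point 1 is integer-valued, has compact support and has total variation at most $CA$. So Point 1 follows from the Sobolev inequality.

Put $\Gamma:=u(\partial E)$. Over the unbounded component of $\mR^n\setminus\Gamma$, the map $u|_E$ is a covering with one sheet. Let $U$ be the set of $z\notin\Gamma$ with $\int_\Gamma|z-z'|^{1-n}d\mathcal H^{n-1}(z')\leq\tau$. Splitting the kernel at the radius $(CA/\tau)^{1/(n-1)}$ shows that $\mR^n\setminus U$ is bounded and has volume at most $C(n,A,\tau)$. For $z\in U$, the directions of the rays from $z$ which meet $\Gamma$ have measure at most $C(n)\tau$.

Let $z,z'\in U$, and consider the disc of radius $\ep|z-z'|$ orthogonal to $[z,z']$ at its midpoint. If $\tau=c(n)\ep^{n-1}$, some point of this disc lies on a ray from $z$ and on a ray from $z'$ which both avoid $\Gamma$. The resulting broken line has length at most $(1+2\ep)|z-z'|$ and lifts to the interior of $E$. We take $\Lambda:=E\cap u^{-1}(U)$. The volume bound follows from Point 1.
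\end{proof}

\section{Proof of Theorem \ref{main1}}\label{proof1}

Let $O$ be an open subset of the interior of an exterior domain. An \emph{$(\ep,L)$-frame} in $O$ is a map $\iota:\mZ^n\to O$ with $\iota(z)\to\infty$ as $z\to\infty$ and
\[
\big|\dist_O(\iota(z),\iota(z'))-|z-z'|\big|\leq\ep|z-z'|+L .
\]
The \emph{depth} of $x\in O$ is $\varrho(x):=\dist_O(x,\iota(\mZ^n))\in[0,\infty]$.

\begin{lemma}\label{drill}
Let $\iota$ be an $(\ep,L)$-frame in $O$ with $\ep\leq\frac12$. Let $\Om\subset O$ be a closed neighborhood of infinity with smooth boundary, possibly disconnected, on which $\varrho\leq L$. For every $\eta>0$ there is a $(2\ep,L')$-Euclidean exterior domain $\Om_1$ with $\Om\subset\Om_1\subset O$ and $|\partial\Om_1|\leq|\partial\Om|+\eta$. Here $L'=L'(n,\ep,L)$, the map $\Phi$ takes values in $\mZ^n$, and $\dist_{\Om_1}(x,\iota(\Phi(x)))\leq L'$.
\end{lemma}

\begin{proof}
Put $\ell:=(2n+L+5)/\ep$. The set $\hat\Om:=\Om\cup\iota(\mZ^n)$ is the union of $\Om$ and finitely many points. Choose a finite set $Y\subset\hat\Om$ such that every point of $\hat\Om$ within distance $5\ell$ of the bounded set $O\setminus\Om$ is joined to $Y$ in $\hat\Om$ by a curve of length at most $1$. Join any $y,y'\in Y$ with $\dist_O(y,y')\leq5\ell$ by a curve in $O$ of length at most $\dist_O(y,y')+1$. Let $\Om_1$ be the union of $\Om$ and thin tubes around these curves, with the corners rounded. Since $n\geq3$, the added area is as small as we wish.

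By construction, $\dist_{\Om_1}\leq\dist_O+5$ for pairs of points of $\hat\Om$ with $\dist_O\leq4\ell$. Every point of $\Om_1$ is therefore at bounded $\dist_{\Om_1}$-distance from some $\iota(z)$, and this defines $\Phi$. Subdivide a segment $[z,z']$ into pieces of length at most $\ell$ and move the division points to $\mZ^n$. This gives $\dist_{\Om_1}(\iota(z),\iota(z'))\leq(1+2\ep)|z-z'|+C$. The lower bound follows from $\dist_{\Om_1}\geq\dist_O$.
\end{proof}

The idea of the next proposition is to leave the largest pieces of the bad set in place. Their number is bounded, so they change distances by a bounded amount. The remaining pieces can be removed at almost no cost in area.

\begin{proposition}\label{shortcuts}
Let $N$ be as in Lemma \ref{basic}, let $(u,w)$ be an $\ep$-chart on $N$ with $\ep\leq10^{-2}$, and let $\Om\subset N$ be an exterior domain. Assume that the energy, $|\partial\Om|$, $\sup_\Om|du|$ and $\vol(\Om\cap\{w>\frac14\})$ are at most $A$. For every $\eta>0$, the interior of $\Om$ contains an exterior domain $\Om_1$ with $|\partial\Om_1|\leq|\partial\Om|+\eta$ which is $(C(n)\ep,L)$-Euclidean with volume control, where $L=L(n,\ep,A,\eta)$.
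\end{proposition}

\begin{proof}
Put $V_Q:=\vol(\{\frac12\leq w\leq\frac34\}\cap u^{-1}Q)$. Points 2 and 3 of Lemma \ref{basic} give $\sum_QV_Q^{(n-2)/n}\leq C$. So the cubes with $V_Q\leq\tau$ contribute a total volume of at most $C\tau^{2/n}$. Let $Y$ consist of the origin and the centers of the other cubes. Then $\#Y\leq C(\tau)$. Put $r:=\mathrm{dist}(u,Y)$.

We fix $\tau$ small. The coarea formula gives generic values $t\in(\frac12,\frac34)$ and $R\in(n,C)$ such that
\[
|\{w=t,\ r>n\}|\leq\eta/5,\qquad|\Om\cap\{w\geq t,\ r=R\}|\leq\eta/5 .
\]
The second choice uses the bounds for $|du|$ and $\vol(\Om\cap\{w>\frac14\})$. Let $O$ be the interior of $\Om$ minus $\{w\geq t,\ r\geq R\}$. On $O\cap\{r\geq R\}$ we have $|du|\leq e^\ep$. Projecting the image of a curve onto the line through its endpoints, we get
\[
|u(x)-u(y)|\leq e^\ep\dist_O(x,y)+2R\,\#Y .
\]

Apply Lemma \ref{skeleton} to $E:=\Om\cap\{w\leq t'\}$, where $t'\in(\frac14,\frac12)$ is given by Lemma \ref{basic}. Choose $\iota(z)\in\Lambda$ with $|u(\iota(z))-z|\leq C$. This is a $(4\ep,C)$-frame in $O$. Its depth is bounded on $\Lambda$, and $\vol(O\setminus\Lambda)\leq C$. Hence some level set of $\varrho$, at a bounded height above $\sup_\Lambda\varrho$, has area at most $\eta/5$. We shrink the corresponding sublevel set slightly, smooth it, and apply Lemma \ref{drill}.

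The resulting domain $\Om_1$ differs from $E$ by a set of bounded volume. Also $|\Phi-u|\leq C$ because $|du|\leq A$. We may thus replace $\Phi$ by $u$, and Point 1 of Lemma \ref{skeleton} gives the volume control.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
We may assume that $\ep$ is small and, by scaling, that $m=1$. Take $u,w,w_1$ from Proposition \ref{existence}. By Lemma \ref{basic}, the unbounded component $\Om$ of a suitable sublevel set of $w_1$ satisfies $|\partial\Om|\leq C(n)$, and $|du|\leq3$ on $\Om$. For a suitable $t<\frac14$, the set $\Om\cap\{w>t\}$ has perimeter at most $C(n,\ep)$. Point 1 of Lemma \ref{basic}, applied to $(u,w_1)$, bounds its volume. We conclude by Proposition \ref{shortcuts} with $\eta=1$.
\end{proof}

\section{Conformal deformations in dimension three}\label{conformal}

Until the end of Section \ref{proof2}, $(X,g)$ is the exterior region of an orientable $3$-manifold with $\scal_g\geq0$, scaled to have mass $1$. Exterior domains are subsets of $X$, and their boundary may meet $\partial X$. The letter $m$ denotes the mass of the metric under consideration.

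\subsection{States}

\begin{definition}
A \emph{state} $(\Om,\gamma,h)$ consists of an exterior domain $\Om$ with boundary $\Si$, an asymptotically flat metric $\gamma$ on $\Om$ with $\scal_\gamma\geq0$, and a smooth function $h\geq0$ with compact support. We require that $H=h$ on $\Si$, and that $\Om$ minimizes $|\partial\Om'|+\int_{\Om'}h\,dv$ among its exterior subdomains $\Om'$.
\end{definition}

If we only know that $H\leq h$, then $\Si$ and the large coordinate spheres are barriers, and a minimizing subdomain is a state. To a state we attach the measure $\mu:=\mathcal H^2|_\Si+h\,dv$ and the numbers
\[
J:=\mu(\Om),\qquad q:=\log m-\tfrac12\log\frac J{16\pi}.
\]
If $h=0$, the Penrose inequality says that $q\geq0$.

A \emph{$T$-descendant} of $(\Om,\gamma,h)$ is a state $(\Om',\psi^4\gamma,\psi^{-2}h)$ such that
\[
\Om'\subset\Om,\qquad1\leq\psi\leq e^T,\qquad m\leq m'\leq e^{2T}m,\qquad J'\leq e^{4T}J .
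\]
It automatically satisfies $J'\geq J$. A $T'$-descendant of a $T$-descendant is a $(T+T')$-descendant. For $\theta>0$, a state is called \emph{$\theta$-slow} if
\begin{equation}\label{slow}
\frac{\capa(K)}m\geq\frac{\mu(K)}J-\theta\quad\text{for all compact }K\subset\Om .
\end{equation}

\subsection{A discrete flow}

A smooth function $\varphi:\Om\to[0,1]$ is \emph{admissible} if it is superharmonic, harmonic near infinity, tends to $0$ there, and satisfies $\partial_\nu\varphi\leq0$ on $\Si$. Its \emph{charge} $\ch(\varphi)$ is the coefficient of $1/r$ at infinity. Integration by parts gives $D(\varphi)\leq\ch(\varphi)$.

\begin{lemma}\label{potential}
For every compact $K\subset\Om$ and $\tau>0$ there is an admissible $\varphi$ with $\ch(\varphi)\leq\capa(K)+\tau$ and $\int_K(1-\varphi)\,d\mu\leq\tau$.
\end{lemma}

\begin{proof}
Take a test function $f$ equal to $1$ near $K$ with $D(f)\leq\capa(K)+\tau$. Take a smooth $\chi\geq0$ which is supported in $\{f=1\}$ and positive on $K$. Let $\varphi_k$ minimize $D(\varphi)+\frac k{4\pi}\int\chi(1-\varphi)^2dv$ among functions vanishing at infinity. Then $\varphi_k$ is admissible. Its charge equals the minimum, which is at most $D(f)$. As $k\to\infty$, $\varphi_k\to1$ weakly in $H^{1,2}$ near $K$, hence in $L^1(K,\mu)$.
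\end{proof}

A \emph{step} of size $s\leq1$ in an admissible direction $\varphi$ replaces $(\gamma,h)$ by $((1+s\varphi)^4\gamma,(1+s\varphi)^{-2}h)$. This preserves $\scal\geq0$ and $H\leq h$, and the step ends by passing to a minimizing subdomain. Consider $k\leq T/s$ successive steps in directions $\varphi_j$ of uniformly bounded charge. We claim that for every Lipschitz function $f:\Om_0\to[0,1]$
\begin{gather}
m_{j+1}=m_j+2s\ch(\varphi_j),\qquad
\mu_{j+1}(f)\geq\mu_j(f)+4s\,\mu_j(f\varphi_j)-r_j,\label{step}\\
r_j\geq0,\qquad\sum_jr_j\leq e^{4T}\int_{\Om_0\setminus\Om_k}|df|\,dv+O(\sqrt s).\label{errors}
\end{gather}
The integral refers to the initial metric. The constant in $O(\sqrt s)$ may depend on the initial state, on $T$ and on the bound for the charges.

The formula for the mass is standard. Put $Z_j:=\Om_j\setminus\Om_{j+1}$ and $\tilde f:=(1+s\varphi_j)^4f$. In the $j$-th state we have $|F\cap\Si_j|+\int_Fh_j\leq P_{\Om_j}(F)$ for bounded $F$. We apply this to $F=Z_j\cap\{\tilde f>t\}$ and integrate over $t$. This gives
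\[
\mu_j(\tilde f)\leq\mu_{j+1}(f)+\int_{Z_j}|d\tilde f|_{\gamma_j}dv^{\gamma_j}.
\]
Thus \eqref{step} holds with $r_j=e^{4T}\int_{Z_j}|df|\,dv+Cs\vol(Z_j)^{1/2}$. The sets $Z_j$ are disjoint. Their union has bounded perimeter, hence bounded volume by the isoperimetric inequality of the initial metric. Now \eqref{errors} follows from the Cauchy--Schwarz inequality.

\begin{lemma}\label{flow}
Let $T,\theta,\tau>0$. Every state with $m,J>0$ has a $T$-descendant which either is $\theta$-slow and satisfies $q'\leq q+\tau$, or satisfies $q'\leq q-2\theta T+\tau$.
\end{lemma}

\begin{proof}
Put $s:=T/k$. As long as the $j$-th state is not $\theta$-slow, Lemma \ref{potential} gives a direction with $\ch(\varphi_j)/m_j\leq\mu_j(\varphi_j)/J_j-\theta$. In particular $\ch(\varphi_j)\leq m_j$, so a step in this direction yields an $s$-descendant. By \eqref{step} with $f=1$,
\[
q_{j+1}\leq q_j-2\theta s+O(s^2+r_j).
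\]
We stop at the first slow state or after $k$ steps. For large $k$, the claim follows from \eqref{errors}.
\end{proof}

\subsection{Almost trapped surfaces}

We want to correct a small positive mean curvature by a conformal change. This needs a trace inequality, which may fail on a given state. The next proposition obtains it on a subdomain while keeping the total mean curvature under control.

\begin{proposition}\label{trapped}
Given $A$, there are constants $\la_0,C$ with the following property. Let $0<\la\leq\la_0$. Let $(\Om,\gamma,h)$ be a state with $m,J\leq A$ which has a $3$-chart of energy at most $A$. Assume that $h\leq\la^21_B$ for a bounded set $B$ with $P_\Om(B)\leq A$. Then there is an outer-minimizing exterior domain $\Om'\subset\Om$, with boundary $\Si'$ of class $W^{2,4}$, such that the following holds with $P:=P_{\Om'}$ and
\[
\cE:=\int_{\Si'}H_++\int_{\Om'}h\,dv .
\]
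\begin{enumerate}[1.]
\item We have $|\Si'|\leq C$ and $\cE\leq C\la$. For all bounded $F\subset\Om'$,
\begin{equation}\label{cheeger}
|F\cap\Si'|+\la\vol(F)\leq P(F)+C\la\big(P(F)+P(F)^{3/2}\big).
\end{equation}
\item For every $\tau>0$ there are a smooth exterior domain $\Om''\subset\Om'$ and a harmonic function $v\geq0$ on $\Om''$, vanishing at infinity, such that $D(v)\leq C\cE+\tau$ and $(1+v)^4\gamma$ has $H\leq0$ and mass in $[m,m+C\cE+\tau]$.
\item Assume that the state is $\theta$-slow and $J\geq1$, and put $\alpha:=\min\{1,(\theta+\cE)^2\}$. There is a bounded set $F_*\subset\Om'$ with $P(F_*)\leq C\alpha$ and $\vol(F\setminus F_*)\leq2K_0P(F)^{3/2}$ for all bounded $F\subset\Om'$. Moreover
\begin{equation}\label{force}
\int_{\Si'}H_+\leq C\alpha+\la^{-1}\int_{\Si'}h .
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
\textbf{Step 1:} Construction of $\Om'$ and proof of Point 1.

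Let $\mathcal T$ be the set of measurable functions $\sigma:\Om\to[0,1]$ such that
\[
\int_F\sigma\,dv\leq4K_0\big(P_\Om(F)+P_\Om(F)^{3/2}\big)\quad\text{for all bounded }F\subset\Om .
\]
It is convex and weak-$*$ compact. We minimize
\[
\mathcal I(\Om',\sigma):=|\partial\Om'|+\int_{\Om'}\big(\la^{-1}h+\la(1-\sigma)\big)\,dv
\]
over $\sigma\in\mathcal T$ and over sets $\Om'\subset\Om$ whose complement has finite volume. If $F_0$ is the set given by Point 4 of Lemma \ref{basic} for the chart on $\Om$, the pair $(\Om\setminus(F_0\cup B),1_{\Om\setminus F_0})$ shows that $\inf\mathcal I\leq C$. Along a minimizing sequence the complements have bounded perimeter and volume. So a minimizer exists by local compactness and lower semicontinuity.

The integrand lies in $[0,2\la]$ and the obstacle is smooth. Thus $\Si'$ is of class $W^{2,4}$, and it is compact by the density estimates. We have $H\leq2\la$, and $H=h$ almost everywhere on $\Si'\cap\Si$. Minimality excludes bounded components of $\Om'$. The bounds for $|\Si'|$ and $\cE$ follow from $\mathcal I\leq C$. Comparison with $\Om'\setminus F$ gives
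\[
|F\cap\Si'|+\la\vol(F)\leq P(F)+\la\int_F\sigma\,dv .
\]
In particular $\Om'$ is outer-minimizing, so that $P_\Om(F)\leq2P(F)$. This proves \eqref{cheeger}.

\medskip\noindent\textbf{Step 2:} For Lipschitz functions $f\geq0$ with compact support in $\Om'$ we have
\begin{equation}\label{trace}
\la\int_{\Si'}f^2\leq(1+C\sqrt\la)\int_{\Om'}|df|^2dv .
\end{equation}

If $\vol(F)\leq\la^{-2}$, then $|F\cap\Si'|+\la\vol(F)\leq(1+C\sqrt\la)P(F)$. This is trivial when $P(F)\geq|\Si'|+\la^{-1}$, and it follows from \eqref{cheeger} otherwise. Let $t_0\geq0$ be the least number with $\vol\{f>t_0\}\leq\la^{-2}$, and put $f_1:=(f-t_0)_+$. The coarea formula gives
\[
\int_{\Si'}f_1^2+\la\int_{\Om'}f_1^2\leq2(1+C\sqrt\la)\int_{\Om'}f_1|df_1| .
\]
By Young's inequality, \eqref{trace} holds for $f_1$.

If $\vol(F)\geq\la^{-2}$, then \eqref{cheeger} implies $P(F)\geq c\la^{1/3}\vol(F)^{2/3}$. This applies to the sets $\{f>t\}$ with $t<t_0$. The resulting Sobolev inequality reads
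\[
\la^{-1/3}t_0\leq\|\min\{f,t_0\}\|_6\leq C\la^{-1/3}\|df\|_2 .
\]
Since $f\leq f_1+t_0$ and $|\Si'|\leq C$, we obtain \eqref{trace}.

\medskip\noindent\textbf{Step 3:} Proof of Point 2.

Let $\Om''\subset\Om'$ have a smooth boundary $\Si''$ which is $W^{2,4}$-close to $\Si'$. The two domains are related by a diffeomorphism which is $C^1$-close to the identity and equals it near infinity. Choose a smooth function $\bar H\geq H_+$ on $\Si''$ which is $L^2$-close to $H_+$. By \eqref{trace}, the bound $H\leq2\la$ on $\Si'$ and the trace embedding into $L^4$, we may assume that
\[
\int_{\Si''}\bar Hf^2\leq3\int_{\Om''}|df|^2dv
\]
for all $f$ vanishing at infinity. Therefore $4\int|dv|^2-\int_{\Si''}\bar H(1+v)^2$ has a minimizer $v\geq0$. It is harmonic and satisfies $4\partial_\nu v=-\bar H(1+v)$, so $(1+v)^4\gamma$ has $H\leq0$. From $4\int|dv|^2=\int\bar H(v+v^2)$ and the Cauchy--Schwarz inequality we get $\int|dv|^2\leq3\int\bar H$. The mass increases by $\frac1{8\pi}\int\bar H(1+v)\leq\int\bar H$. This proves Point 2.

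\medskip\noindent\textbf{Step 4:} Proof of Point 3.

Apply \eqref{slow} to $K:=\Si\cup\overline{\Om\setminus\Om'}$. Since $\mu(K)\geq J-\int_{\Om'}h\,dv$, the capacity of $\Si'$ in $\Om'$ is at least $m-C(\theta+\cE)$. The factor $(1+v)^4$ does not decrease capacities. So Point 2 of Proposition \ref{existence}, applied to $(\Om'',(1+v)^4\gamma)$ with $\ep=1$, gives a chart of energy at most $C\sqrt\alpha$. After adding $v$ to it, we have a $3$-chart for $\gamma$ of energy at most $C\sqrt\alpha$. Point 4 of Lemma \ref{basic} provides a set in $\Om''$, which we carry to $\Om'$ by the diffeomorphism. This is $F_*$.

Let $V$ be a smooth vector field with $|V|\leq1$ and compact support in the interior of $\Om$. Let $\Om'_s$ be the image of $\Om'$ under its flow, and put $Z_s:=\Om'_s\setminus\Om'$. For bounded $F\subset\Om$, the outer-minimizing property bounds the trace of $F\cap\Om'_s$ on $\partial\Om'_s$ by $(1+O(s))P_\Om(F)$, uniformly in $F$. Integrating in time, we get $\vol(F\cap Z_s)\leq2sP_\Om(F)$ for small $s>0$. Hence
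\[
\sigma_s:=\Big(1-\frac s{K_0}\Big)\sigma1_{\Om'}+\frac s{K_0}1_{\Om'\setminus F_*}+1_{Z_s}
\]
belongs to $\mathcal T$, because $(1-\frac s{K_0})4K_0+2s+2s=4K_0$. We divide the inequality $\mathcal I(\Om'_s,\sigma_s)-\mathcal I(\Om',\sigma)\geq0$ by $s$ and let $s\to0$. This yields
\[
-\int_{\Si'}H\,\gamma(V,\nu)\leq\la^{-1}\int_{\Si'}h|V|+\la\vol(F_*).
\]
By \eqref{cheeger}, $\la\vol(F_*)\leq C\alpha$. Taking the supremum over $V$ and using $H=h$ on $\Si'\cap\Si$, we obtain \eqref{force}.
\end{proof}

\section{Almost equality in the Penrose inequality}\label{almost}

\subsection{The result}

We fix $\ep\leq10^{-3}$. In this section and the next one, constants depend only on $\ep$ unless stated otherwise.

\begin{definition}
An \emph{$L$-wall} is a finite union $W\subset X$ of compact surfaces with piecewise smooth boundary, together with a $(25\ep,L)$-frame in $(\mathrm{int}(X)\setminus W,g)$, such that $\{\varrho>L\}$ lies in a bounded set $B$ with $P_X(B)\leq L$.
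\end{definition}

A wall blocks all shortcuts, but it may leave deep wells in place.

\begin{proposition}\label{wall}
There are $L_0,C,\delta_0$ with the following property. Let $0<\delta\leq\delta_0$. Let $\psi^4g$ be an asymptotically flat metric on an exterior domain $\Om$ with $\scal\geq0$, $H\leq0$ and mass $m\in[1,2]$. Assume that
\begin{enumerate}[1.]
\item $1\leq\psi\leq e^\ep(1+v)$, where $v\geq0$ vanishes at infinity and $\int_\Om|dv|_g^2\,dv^g\leq\delta$;
\item every exterior subdomain has boundary area at least $16\pi m^2-\delta$ for $\psi^4g$.
\end{enumerate}
Then $X$ has an $L_0$-wall of area at most $C\delta^2$.
\end{proposition}

\subsection{Proof of Proposition \ref{wall}}

\textbf{Step 1:} A slow state and its chart.

We pass to a minimizing subdomain with $h=0$. This is a state with $q\leq C\delta$, and all its descendants have $q\geq0$. By Lemma \ref{flow} it has a $C\delta$-slow $\ep$-descendant with $q\leq C\delta$. We denote this descendant by $(\Om,\gamma,0)$ and work with $\gamma$ until Step 4. Its mass lies in $[1,3]$, and
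\begin{equation}\label{slow0}
|\Si|=16\pi m^2+O(\delta),\qquad\capa(K)\geq m\frac{|K|}{|\Si|}-C\delta\quad\text{for compact }K\subset\Si .
\end{equation}
Let $\varphi$ be the potential of $\Si$. Then $m-C\delta\leq D(\varphi)\leq m$. By Proposition \ref{existence}, the metric $(1-\varphi/2)^4\gamma$ has an $\ep$-chart $(u,w)$ of energy at most $C\delta$, and we add $v$ to it. It is a $3$-chart for $\gamma$, and
\begin{equation}\label{lip}
g\leq\gamma\leq e^{12\ep}g\quad\text{and}\quad|du|_g\leq e^{7\ep}\qquad\text{on }\{w<1\}.
\end{equation}
Lemma \ref{basic} and the outer-minimizing property give
\begin{equation}\label{apriori}
|\Si\cap\{w>t\}|\leq C(t)\delta^2\quad\text{for }t>0,\qquad\vol\{\varphi-w>\tfrac14\}\leq C .
\end{equation}

\medskip\noindent\textbf{Step 2:} For every $\eta>0$ there is $R$ such that, if $\delta$ is small enough, then after a translation of $u$ we have $|\Si\cap\{|u|>R\}|\leq\eta$.

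We use a concentration-compactness argument. Suppose that the claim fails along a sequence of examples with $\delta_i\to0$ and $R_i\to\infty$. Put $a_Q:=|\Si\cap\{w\leq\frac14\}\cap u^{-1}Q|$. Point 2 of Lemma \ref{basic}, applied to $(\varphi-w-\frac14)_+$, gives $\sum_Qa_Q^{1/2}\leq C$. Since $\sum_Qa_Q\geq1$, some cube has $a_Q\geq c$, and we translate it to the origin. After passing to a subsequence, the masses converge to some $m$, and
\[
a:=\lim_{R\to\infty}\lim_{i\to\infty}\frac{|\Si\cap\{|u|\leq R\}|}{|\Si|}
\]
exists along integers $R$ and lies in $(0,1)$. We will contradict the Penrose inequality by letting only this part of $\Si$ grow.

Let $\chi$ be equal to $1$ on $B(0,2R)$, equal to $0$ outside $B(0,R^2)$, and affine in $\log|z|$ in between. Put
\[
\zeta:=\min\{1,(3-4w)_+\}\,\chi(u),\qquad f:=(1-2w)_+\min\{1,(2-|u|/R)_+\}.
\]
Then $\zeta=1$ on the support of $f$. Fix $T$ and perform $k$ steps of size $s=T/k$. In the $j$-th step we use the direction given by Lemma \ref{potential} for $K_j:=\Si_j\cap\{\zeta=1\}$ and $\tau=s$. Since $\capa_j(K_j)\leq m_j$, the masses and charges stay below a constant $C(T)$. Below, $o(1)$ denotes quantities which tend to $0$, uniformly in $j$, when first $s\to0$, then $i\to\infty$, then $R\to\infty$.

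Let $\phi_j$ be the potential of $\Si_j$ in the $j$-th state, extended by $1$ to $\Om$. Its energy for $\gamma$ is at most $m_j$. The Sobolev inequality for $\phi_j(7-8w)_+$ gives $\|\phi_j\|_{L^6(\{w<3/4\})}\leq C(T)$. In particular $(\Om\setminus\Om_j)\cap\{w<\frac34\}$ has volume at most $C(T)$. By Point 1 of Lemma \ref{skeleton} we also have $\|d(\chi\circ u)\|_{L^3(\{w<3/4\})}=o(1)$. Since the energy of $w$ tends to $0$, H\"older's inequality gives
\begin{equation}\label{small}
\int_\Om\phi_j^2|d\zeta|^2dv=o(1),\qquad\int_{\Om\setminus\Om_k}|df|\,dv=o(1).
\end{equation}

We test the capacity of $K_j$ in the $j$-th state with $\phi_j\sin(\frac\pi2\zeta)$, and the capacity of $\Si\cap\{\zeta=0\}$ in the initial state with $\phi_j\cos(\frac\pi2\zeta)$. Since the conformal factors lie in $[1,e^T]$, \eqref{small} yields
\[
\capa_j(K_j)+\capa(\Si\cap\{\zeta=0\})\leq\capa_j(\Si_j)+o(1)\leq m_j+o(1).
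\]
By \eqref{slow0}, the second term on the left is at least $(1-a)m-o(1)$. Hence $\ch(\varphi_j)\leq m_j-(1-a)m+o(1)$, and \eqref{step} implies
\[
m_k\leq(1-a)m+e^{2T}am+o(1).
\]
On the other hand, $\mu_j(f\varphi_j)\geq\mu_j(f)-s$, and $\mu_0(f)\geq16\pi m^2a-o(1)$ by \eqref{apriori}. So \eqref{step}, \eqref{errors} and \eqref{small} give
\[
|\Si_k|\geq\mu_k(f)\geq16\pi m^2a\,e^{4T}-o(1).
\]
The Penrose inequality for the last state now shows that $e^{2T}\sqrt a\leq1-a+e^{2T}a$. Since $a<\sqrt a$, this is false for large $T$.

\medskip\noindent\textbf{Step 3:} There is a constant $R$ such that $|\Si\cap\{w<\frac12,\ |u|\geq2R\}|\leq C\delta^2$.

Take $\eta$ small and $R\geq\eta^{-1}$ as in Step 2. Put $\kappa:=\min\{1,(2-|u|/R)_+\}$ and $\xi:=\varphi-\kappa-w$. For $k\in[\frac14,\frac12]$ let
\[
y(k):=\int_{\{\xi>k\}}|d\xi|^2dv,\qquad a(k):=|\Si\cap\{\xi>k\}|,\qquad V(k):=\vol\{\xi>k\}.
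\]
The function $\varphi-(\xi-k)_+$ equals $1$ on $\Si\cap\{\xi\leq k\}$. By \eqref{slow0}, its energy $D$ is at least $D(\varphi)-C\delta-Ca(k)$. On $\{\xi>k\}$ this function equals $k+\kappa+w$, and elsewhere it equals $\varphi$. Therefore
\[
\int_{\{\xi>k\}}|d\varphi|^2dv\leq\int_{\{\xi>k\}}|d(\kappa+w)|^2dv+C\delta+Ca(k),
\]
and thus
\begin{equation}\label{caccioppoli}
y(k)\leq C\big(\delta+a(k)+R^{-2}V(k)\big).
\end{equation}
By Step 2 and \eqref{apriori}, this gives $y(\frac14)\leq C(\delta+\eta)$. For $k<k'$, Point 1 of Lemma \ref{basic} applied to $(\xi-k)_+$ gives
\[
a(k')\leq C(k'-k)^{-4}y(k)^2,\qquad V(k')\leq C(k'-k)^{-6}y(k)^3 .
\]
Inserting this in \eqref{caccioppoli}, we get $y(k')\leq C\delta+C(k'-k)^{-6}y(k)^2$, with $C$ independent of $\eta$ and $R$. For small $\eta$ and $\delta$, Lemma \ref{iteration} gives $y(\frac38)\leq C\delta$. Hence $a(\frac12)\leq C\delta^2$, which implies the claim.

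\medskip\noindent\textbf{Step 4:} Conclusion.

Choose generic $t\in(\frac14,\frac12)$ and $R'\in(2R,3R)$ with $|\{w=t\}|\leq C\delta^2$, and put
\[
W:=\{w=t\}\cup\big(\Si\cap\{w\leq t,\ |u|\geq R'\}\big).
\]
Its area for $g$ is at most $C\delta^2$. Consider a curve in $X\setminus W$ between two points $x,y\in\Om\cap\{w<t\}$. It stays in this set before its first and after its last contact with $\Si$, and $|u|<R'$ at these two contacts. By \eqref{lip},
\begin{equation}\label{lower}
|u(x)-u(y)|\leq e^{7\ep}\dist_{X\setminus W}(x,y)+6R .
\end{equation}

Adding $\varphi$ and $w$ to the chart gives a function $w'$ of bounded energy such that $\varphi,w<\ep$ on $\{w'<1\}$. Then $(u,w')$ is a $7\ep$-chart for $g$. Let $E$ be a sublevel set of $w'$ with boundary area at most $C$. It is disjoint from $\Si\cup W$. Take $\Lambda\subset E$ from Lemma \ref{skeleton} and choose $\iota(z)\in\Lambda$ with $|u(\iota(z))-z|\leq C$. By \eqref{lower}, this is a $(25\ep,C)$-frame. Its depth is bounded on $\Lambda$, and $\vol(E\setminus\Lambda)\leq C$. So there is a bounded height $t''>\sup_\Lambda\varrho$ for which the bounded set $B:=(X\setminus E)\cup\{\varrho>t''\}$ has perimeter at most $C$. Thus $W$ is an $L_0$-wall for a suitable $L_0$. \qed

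\section{Proof of Theorem \ref{main2}}\label{proof2}

We will show that either $X$ is a Schwarzschild exterior, or its interior contains a $(C\ep,L)$-Euclidean exterior domain of boundary area less than $16\pi$, with $C$ universal. This is enough, since in the first case the image of $X$ in $M$ has the required properties.

Let $u$ be the harmonic map of (e), and define $w$ by \eqref{defect} without the terms $1-\phi_j$. By (e), this gives an $\ep$-chart on $X$ of bounded energy. The function $\Psi:=\sum_j(1+|du^j|^2)^{1/4}$ also has bounded energy. We fix a small $\la>0$ depending only on $\ep$. The constants $C$ below do not depend on $\la$.

\medskip\noindent\textbf{Step 1:} We may assume that there is an $L_0$-wall of area at most $C\la^2$.

Apply Proposition \ref{trapped} to the state $(X,g,0)$. If $|\Si'|\geq16\pi-\la$, then Point 2 of that proposition allows us to use Proposition \ref{wall} with $\delta=C\la$. This gives the wall.

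Suppose that $|\Si'|<16\pi-\la$. By Lemma \ref{basic} and \eqref{cheeger}, we have $\vol(\Om'\cap\{w>\frac14\})\leq C/\la$. For large $t$, the coarea formula therefore gives a level of $\Psi$ in $(t,2t)$ whose area in $\Om'$ is at most $C\la^{-1/2}t^{-1}$. We cut along such a level with $t=\la^{-2}$ and smooth. We obtain an exterior domain of boundary area at most $16\pi-\la/2$ on which $|du|$ is bounded in terms of $\la$. In this case Proposition \ref{shortcuts} with $\eta=\la/4$ proves the theorem.

\medskip\noindent\textbf{Step 2:} The penalized functional.

Let $\beta\leq C\la^2$ be the infimum of the areas of $L_0$-walls. If $\beta>0$, put $b:=2\beta$. If $\beta=0$, let $b\in(0,\la)$ be arbitrary. In both cases $b<\la$. Choose an $L_0$-wall $W$ of area less than $b$, with depth $\varrho$ and set $B$.

Let $L_1>L_0$ be a constant, independent of $\la$, which will be fixed in Step 3. We smooth a cut-off function of $\varrho$ and multiply it by a cut-off function which vanishes very close to $W$. In this way we get a smooth $h:X\to[0,\la^2]$ such that
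\begin{itemize}
\item $h=0$ on $\{\varrho\leq L_1\}$;
\item $h=\la^2$ on $\{\varrho\geq L_1+2\}$, except on a set of volume at most $b$;
\item $\int_U|dh|\,dv\leq\vol(U)+b$ for all open sets $U$.
\end{itemize}
Let $\Om_0$ minimize $|\partial\Om|+\int_\Om h\,dv$ in $X$. Then $(\Om_0,g,h)$ is a state, with numbers $J_0$ and $q_0$.

Suppose that $q_0>b$, so that $J_0<16\pi e^{-2b}<16\pi-5b$. By the coarea formula, $\varrho$ has a level $t\in(L_1+2,L_1+2+\la^{-2})$ whose area in $\Om_0$ is at most $\int_{\Om_0}h\,dv+b$. We remove from $\Om_0$ the set $\{\varrho>t\}$ and a thin neighborhood of $W\cup\partial\Om_0$, and we smooth the result. Its boundary area is at most $J_0+4b$. Lemma \ref{drill} with $\eta=b$ then proves the theorem.

From now on we may therefore assume that $q_0\leq b$ for all the above choices. In particular $J_0\geq1$. Comparison with $X\setminus B$ gives $J_0\leq16\pi+L_0$. So Proposition \ref{trapped} applies to every $\ep$-descendant of $(\Om_0,g,h)$, with $A$ depending only on $\ep$.

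\medskip\noindent\textbf{Step 3:} Every $\ep$-descendant satisfies $q\geq-C\cE\geq-C\la$. If it is $\theta$-slow, then
\begin{equation}\label{key}
\cE\leq C(\theta^2+b).
\end{equation}

In this step the metric and the function $h$ are those of the descendant. Its minimizing property, Point 2 of Proposition \ref{trapped} and the Penrose inequality give
\begin{equation}\label{sandwich}
J-\cE\leq|\Si'|\leq16\pi(m+C\cE)^2 .
\end{equation}
This proves the first claim.

Assume that the state is $\theta$-slow, and take $\alpha$ and $F_*$ from Proposition \ref{trapped}. For $t\geq L_0$ put
\[
F_t:=F_*\cup(\Om'\cap\{\varrho>t\}),\qquad V(t):=\vol(F_t\setminus F_*).
\]
Away from $W$, the function $\varrho$ is locally $1$-Lipschitz or locally infinite. Hence for almost every $t$
\[
P(F_t)\leq-V'(t)+C(\alpha+b),\qquad V(t)\leq2K_0P(F_t)^{3/2}.
\]
Moreover $V(L_0)\leq2K_0P(B\cap\Om')^{3/2}\leq C$. If $-V'>\alpha+b$ almost everywhere on $(L_0,L_1)$, then $V>0$ and $(V^{1/3})'\leq-c$ there. We fix $L_1$ so large that this is impossible. Then there is $t<L_1$ with $P(F_t)\leq C(\alpha+b)$.

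The set $F_t$ contains $\Om'\cap\{h>0\}$. So \eqref{cheeger} gives
\[
\la^{-1}\int_{\Si'}h+\int_{\Om'}h\,dv\leq\la|F_t\cap\Si'|+\la^2\vol(F_t)\leq C(\alpha+b).
\]
Together with \eqref{force}, this shows that $\cE\leq C(\theta^2+\cE^2+b)$. Since $\cE\leq C\la$, the term $\cE^2$ can be absorbed, and \eqref{key} follows.

\medskip\noindent\textbf{Step 4:} We have $\beta=0$.

For $T\in[0,\ep]$ let $q(T)\leq q_0\leq b$ be the infimum of $q$ over all $T$-descendants, and put $y(T):=3b-q(T)$. This function is non-decreasing, and $0<y\leq C\la$ by Step 3.

Let $T<T'\leq\ep$. We apply Lemma \ref{flow} to a $T$-descendant with $q\leq q(T)+b$, with time $T'-T$, with $\tau=b$ and with $\theta:=y(T')/(T'-T)$. The second alternative of the lemma would give a $T'$-descendant with $q\leq3b-2y(T')<q(T')$, which is absurd. So there is a $\theta$-slow $T'$-descendant with $q\leq q(T)+2b\leq3b$. By Step 3,
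\[
y(T)\leq Cb+C(T'-T)^{-2}y(T')^2 .
\]
For small $\la$, Lemma \ref{iteration} applied to $k\mapsto y(\ep-k)$ gives $y(\ep/2)\leq Cb$. In particular $|q_0|\leq Cb$.

Now take $T=0$ and $T'=\sqrt b$. We get a $C\sqrt b$-slow $\sqrt b$-descendant with $q\leq3b$. By \eqref{key} and \eqref{sandwich}, its subdomain $\Om'$ satisfies
\begin{equation}\label{last}
\cE\leq Cb,\qquad\big||\Si'|-16\pi m^2\big|\leq Cb .
\end{equation}
Point 2 of Proposition \ref{trapped} lets us apply Proposition \ref{wall} with $\delta=Cb$. Hence $\beta\leq Cb^2\leq C\la b$. For small $\la$ this excludes $b=2\beta>0$.

\medskip\noindent\textbf{Step 5:} Conclusion.

Since $\beta=0$, we may let $b\to0$ on the fixed manifold $(X,g)$. We now measure everything with $g$. By Step 4 we have $J_0\to16\pi$, and the domains of \eqref{last} satisfy $|\Si'|\to16\pi$ and $\int_{\Om'}h\,dv\to0$. Thus they minimize the functionals of Step 2 up to errors tending to $0$.

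After passing to a subsequence, $h$ converges in $L^1_{\rm loc}$ to a function $h_\infty$, which is Lipschitz by the third property of $h$. The domains $\Om'$ converge locally to a set $\Om_\infty$ whose complement has finite volume. This set minimizes $|\partial\Om|+\int_\Om h_\infty\,dv$ under compactly supported changes in $X$, and $h_\infty=0$ on its closure. Its boundary is therefore a smooth minimal surface of finite area, which is compact by the monotonicity formula. By (d), $\Om_\infty=X$.

Cutting along suitable large spheres, we split $X\setminus\Om'$ into a part whose volume tends to $0$ and a part which leaves every compact set. The area of the cut tends to $0$. Let $a$ be the perimeter of the second part; its volume is eventually at most $a^{3/2}$. Since $X$ is outer-minimizing,
\[
|\partial X|+a\leq16\pi+o(1).
\]
Using $X$ as a competitor for $J_0$, we also get
\[
16\pi-o(1)\leq|\partial X|+\int_Xh\,dv\leq|\partial X|+\la^2a^{3/2}+o(1).
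\]
As $a$ is bounded and $\la$ is small, these two inequalities force $a\to0$ and $|\partial X|=16\pi$. By (f), $X$ is a Schwarzschild exterior. \qed

\section{Application to the mass of the Yamabe operator}\label{yamabe}

We return to the setting of \cite{HH}. Let $(M,g)$ be closed with positive Yamabe operator, and let $g$ be flat near $p$. The Green function at $p$ has the expansion
\[
G=\frac1{(n-2)\omega_{n-1}r^{n-2}}+m(M,g)+o(1).
\]
The metric $((n-2)\omega_{n-1}G)^{4/(n-2)}g$ on $M\setminus\{p\}$ is scalar-flat. Inversion shows that it is asymptotically flat with mass $2(n-2)\omega_{n-1}m(M,g)$. Let $\mathcal A(\ep,\ell)\in[0,\infty]$ be the infimum of the boundary areas of its $(\ep,\ell)$-Euclidean exterior domains.

\begin{corollary}
For all $n\geq3$, $\ep\in(0,1)$ and $\ell>0$ we have
\[
2(n-2)\omega_{n-1}\,m(M,g)\geq\min\Big\{\Big(\frac\ell{L(n,\ep)}\Big)^{n-2},\ \Big(\frac{\mathcal A(\ep,\ell)}{C_n}\Big)^{\frac{n-2}{n-1}}\Big\}.
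\]
If $n=3$ and $M$ is orientable, this holds with $C_3=16\pi$ and with the constant $L$ of Theorem \ref{main2}.
\end{corollary}

\begin{proof}
Let $m$ be the left hand side. By (a), either $m>0$, or $m=0$ and $\mathcal A(\ep,\ell)=0$. If $0<m<(\ell/L)^{n-2}$, the domain given by Theorem \ref{main1} or Theorem \ref{main2} is $(\ep,\ell)$-Euclidean. Hence $\mathcal A(\ep,\ell)\leq C_nm^{(n-1)/(n-2)}$.
\end{proof}

\end{document}
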